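# Cercignani's conjecture, entropy production, and uniform logarithmic Sobolev inequalities for Kac's particle system

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we determine for which collision kernels Boltzmann's entropy production controls the relative entropy linearly. Let $\gamma$ be the exponent of the relative velocity and $\nu\in[0,2]$ the order of the angular singularity, where $\nu=0$ means angular cutoff and $\nu=2$ the Landau operator. We prove that the linear inequality holds if and only if $\gamma+\nu\ge2$, as conjectured by Desvillettes, Mouhot, and Villani. Its constant depends only on the kernel, the dimension, the mass, and the temperature. We obtain it as the mean field limit of an entropy production inequality, uniform in $N$, for Kac's $N$-particle system with conserved momentum and energy. Below the threshold, the $N$-particle constant is shown to be of order $N^{(\gamma+\nu)/2-1}$, up to a logarithm.

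## 1. Introduction

The $H$-theorem says that collisions drive a dilute gas towards a Maxwellian $M$, but gives no rate. Cercignani [8] proposed in 1982 that the entropy production $D(f)$ should dominate a multiple of the relative entropy $H(f|M)$. Earlier, Kac [19] had suggested deducing the rate from a linear system of $N$ randomly colliding particles, whose mean field limit is the homogeneous Boltzmann equation. The entropic form of his question is whether this system satisfies an entropy production inequality with a constant independent of $N$.

Cercignani's inequality fails for the usual cutoff kernels, even for smooth densities with many moments [2]. It holds with an arbitrarily small loss in the exponent under additional bounds on $f$ [24, 25]. Two positive cases of the linear inequality are classical. Desvillettes and Villani [13] proved it for the Landau operator with Maxwellian molecules, $(\gamma,\nu)=(0,2)$; see [11] for hard potentials. Villani [25] proved it for Boltzmann kernels bounded below by a multiple of $1+|v-v_*|^2$, which corresponds to $(\gamma,\nu)=(2,0)$. In both cases the constant degenerates when $f$ concentrates near a line. Desvillettes, Mouhot, and Villani [12] conjectured that the inequality holds exactly when $\gamma+\nu\ge2$. To our knowledge, it was not known for any Boltzmann kernel with $\gamma<2$.

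For the particle system, uniform spectral gaps are known [18, 7], as are estimates uniform in time for chaotic data [21, 15]. Less is known about entropy production. For Kac's one-dimensional caricature, which does not conserve momentum, Villani [25] obtained a uniform constant for quadratic collision rates. For constant rates he obtained a lower bound of order $1/N$ and conjectured that this order is correct; see also [5, 6]. Einav [14] proved upper bounds $N^{-\eta}$, for every $\eta<1$, for constant rates in any dimension. We know of no earlier uniform inequality for binary collisions that conserve both momentum and energy.

Our approach follows the principle that Delgadino, Gvalani, Pavliotis, and Smith [10] developed for weakly interacting diffusions. By testing the $N$-particle logarithmic Sobolev inequality on tensor products, they show that its constant is asymptotically at most the mean field dissipation constant. They also show that tensorising a non-minimising steady state forces the $N$-particle constant to degenerate at an explicit rate. We use both parts of this principle. The first reduces Cercignani's inequality to a statement about a linear reversible process on a sphere. In the second, the non-minimising steady state is replaced by a Maxwellian that is too cold, whose missing energy is carried by a vanishing fraction of the particles.

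Most of the work goes into the uniform inequality. As in [4, 24, 25], we write the entropy as the integral of the Fisher information along a heat flow. The new observation is that this flow acts on each collision sphere as a spherical heat flow run by a random clock. A first moment bound on the clock trades powers of the relative velocity for angular derivatives, exactly along the line $\gamma+\nu=2$. It then remains to treat nearly collinear configurations, where binary collisions lose ellipticity. We do this with a Hardy inequality when $\gamma<2$, and with a reduction to three particles when $\gamma=2$.

**Organization of the paper.** Section 2 introduces the models and the classical facts that we use. Section 3 states the results. Section 4 compares the heat flow with collisions. Sections 5 to 9 prove Theorems 3.1 to 3.5, in that order.

## 2. Set up, assumptions, and notation

Throughout, $d\ge2$. Spheres carry their uniform probability measure. We write $\operatorname{Ent}F=\int F\log F-\int F\,\log\int F$ and $|a\wedge b|^2=|a|^2|b|^2-(a\cdot b)^2$. Constants $c,C>0$ may depend on $d$, on the kernel, and on the exponent $a$ below, but never on $N$ or on the density.

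### 2.1. Collisions

For $v,v_*\in\mathbb R^d$, let $r=|v-v_*|$ and $\omega=(v-v_*)/r$. A collision preserves $v+v_*$ and $r$. It replaces $\omega$ by $\omega'$ at rate $r^\gamma b(\theta)\,d\omega'$, where $\theta$ is the angle between $\omega$ and $\omega'$. The pairs that can be reached in this way form the *collision sphere* of $(v,v_*)$.

**Assumption 2.1.** We have $\gamma+\nu/2>-d$, and one of the following holds.

- $\nu=0$: the function $b\ge0$ satisfies $0<\int b\,d\omega'<\infty$.
- $0<\nu<2$: the function $b\ge0$ is integrable away from $\theta=0$, and lies between two positive multiples of $\theta^{-(d-1)-\nu}$ near $\theta=0$.
- $\nu=2$: the jumps of $\omega$ are replaced by the diffusion with generator $r^\gamma\Delta_\omega$.

For $h\ge0$ on a unit sphere, put
$$\mathsf H(h)=\operatorname{Ent}h,\qquad \mathsf J(h)=4\int|\nabla\sqrt h|^2\,d\omega .$$
With $h'=h(\omega')$, the entropy production on $S^{d-1}$ is
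$$\mathsf D(h)=\frac12\iint b\,(h'-h)\log\frac{h'}h\,d\omega\,d\omega'\quad(\nu<2),\qquad \mathsf D(h)=\mathsf J(h)\quad(\nu=2).$$
For $0<a<1$ we also use the quadratic form
$$\mathsf G^a(g)=\iint\frac{(g'-g)^2}{\theta^{d-1+2a}}\,d\omega\,d\omega'.$$

### 2.2. The mean field equation

A probability density $f$ on $\mathbb R^d$ is *normalised* if $\int vf=0$ and $\int|v|^2f=d$. Let $M_s$ be the centred Gaussian density with covariance $s\,\mathrm{Id}$, let $M=M_1$, and let $H(f|g)=\int f\log(f/g)$. The entropy production of the Boltzmann or Landau equation is
$$D(f)=\frac12\iint r^\gamma\,\mathsf D(f\otimes f)\,dv\,dv_*,$$
where $\mathsf D$ is evaluated on the collision sphere of $(v,v_*)$. Cercignani's constant is
$$\lambda_\infty=\inf\Big\{\frac{D(f)}{H(f|M)}:\ f\text{ normalised},\ 0<H(f|M)<\infty\Big\}.$$

### 2.3. The particle system

For $N\ge3$, let
$$E=\Big\{v\in(\mathbb R^d)^N:\sum_iv_i=0\Big\},\qquad \mathcal S_N=\{v\in E:|v|^2=dN\},$$
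and let $\sigma$ be the uniform probability measure on $\mathcal S_N$.

For a set of indices $A$, let $E_A\subset E$ be the subspace of vectors supported on $A$, and let $P_A$ be the orthogonal projection onto it. We write
$$v=y+\sqrt{u_A}\,\omega_A,\qquad u_A=|P_Av|^2,\quad y\perp E_A .$$
An *$A$-fibre* is obtained by fixing $y$ and varying the unit vector $\omega_A\in E_A$. A subscript $A$ on $\mathsf H,\mathsf J,\mathsf D$, or $\mathsf G^a$ means that the functional is evaluated on the $A$-fibre through $v$. For a pair $e=\{i,j\}$, the fibres are the collision spheres, and $r_e=|v_i-v_j|=\sqrt{2u_e}$.

In Kac's system each pair collides at $1/N$ times the rate above. The entropy production of a density $F$ with respect to $\sigma$, and the associated constant, are
$$D_N(F)=\frac1N\sum_e\int r_e^\gamma\,\mathsf D_e(F)\,d\sigma,\qquad \lambda_N=\inf_F\frac{D_N(F)}{\operatorname{Ent}F}.$$
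As the particles are indistinguishable, the infimum is over probability densities with $0<\operatorname{Ent}F<\infty$ that are *symmetric*, that is, invariant under relabelling.

### 2.4. Classical inequalities

**Theorem A** ([1, 20, 9]). *On a round sphere of dimension $n\ge1$ and radius $\varrho$, let $F\ge0$ be nonzero with finite entropy. Put $F_t=e^{t\Delta}F$ and $I(F)=4\int|\nabla\sqrt F|^2$.*

*(a) The function $t\mapsto I(F_t)$ is nonincreasing, $\operatorname{Ent}F-\operatorname{Ent}F_t=\int_0^tI(F_s)\,ds$, and $\operatorname{Ent}F\le\frac{\varrho^2}{2n}I(F)$.*

*(b) The Li–Yau inequality $|\nabla F_t|^2/F_t\le\Delta F_t+\frac n{2t}F_t$ holds pointwise.*

*(c) If $\varrho=1$ and $t\le1$, the heat kernel satisfies $p_t+t|\partial_tp_t|\le C_nt^{-n/2}e^{-\theta^2/(C_nt)}$.*

On $\mathcal S_N$ we have $n=d(N-1)-1\ge\varrho^2/2$. Hence
$$\operatorname{Ent}F\le\frac1{1-e^{-t}}\int_0^tI(F_s)\,ds\qquad\text{for all }t>0.\tag{2.1}$$

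**Theorem B** (Rothaus; see [1, Lemma 5.1.4]). *On a probability space, $\operatorname{Ent}(g^2)\le\operatorname{Ent}\big((g-\int g)^2\big)+2\operatorname{Var}g$.*

## 3. Main results

We start with the kinetic counterpart of the comparison between the two constants in [10]. Related limits for Kac's caricature appear in [5, 6].

**Theorem 3.1.** *Under Assumption 2.1, $\limsup_{N\to\infty}\lambda_N\le\lambda_\infty$.*

To make use of this we need lower bounds on $\lambda_N$. The first is a factorisation of the entropy over collision spheres.

**Theorem 3.2.** *There is $C=C(d)$ such that, for every $N\ge3$ and every symmetric $F\ge0$ of finite entropy on $\mathcal S_N$,*
$$\operatorname{Ent}F\le\frac CN\sum_e\int r_e^2\,\mathsf H_e(F)\,d\sigma .$$

An angular singularity allows a lower power of $r_e$. Set
$$\kappa=\Big(1-\frac{\gamma+\nu}2\Big)_+ .$$

**Theorem 3.3.** *Under Assumption 2.1 with $\gamma\le2$, we have $\lambda_N\ge cN^{-\kappa}$ for all $N\ge3$. In particular, $\inf_N\lambda_N>0$ when $\gamma+\nu\ge2$.*

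The exponent cannot be improved.

**Theorem 3.4.** *Under Assumption 2.1, suppose that $\gamma+\nu<2$.*

*(a) There are normalised densities $f_R\ge cM_{1/2}$, converging to $M$ in the Schwartz topology as $R\to\infty$, with $D(f_R)/H(f_R|M)\to0$.*

*(b) For all large $N$, $\lambda_N\le CN^{-\kappa}(\log N)^{1-\nu/2}$.*

In dimension three, these results give the following orders.

| Interaction | $(\gamma,\nu)$ | Lower bound on $\lambda_N$ | Upper bound on $\lambda_N$ |
|---|---|---|---|
| Landau, Maxwellian or hard potentials | $([0,1],2)$ | $1$ | $1$ |
| Hard spheres | $(1,0)$ | $N^{-1/2}$ | $N^{-1/2}\log N$ |
| Cutoff Maxwellian molecules | $(0,0)$ | $N^{-1}$ | $N^{-1}\log N$ |
| Landau–Coulomb | $(-3,2)$ | $N^{-3/2}$ | $N^{-3/2}$ |

We do not know whether the logarithms are necessary.

### 3.1. Consequences for the Boltzmann and Landau equations

Combining these results settles the conjecture of [12] on the linear inequality.

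**Theorem 3.5.** *Under Assumption 2.1, there is $\lambda>0$ such that*
$$D(f)\ge\lambda\,H(f|M)\qquad\text{for every normalised }f\text{ of finite entropy}$$
*if and only if $\gamma+\nu\ge2$. For $\gamma\le2$, this is also equivalent to $\inf_N\lambda_N>0$.*

**Remark 3.6.** The constant does not depend on the entropy, the higher moments, or the covariance matrix of $f$. In the other direction, Theorem 3.4(a) shows that bounds on moments and derivatives, together with a Gaussian lower bound, do not restore the inequality when $\gamma+\nu<2$.

**Remark 3.7.** The borderline singularity $b\asymp\theta^{-(d-1)}$ has threshold $\gamma=2$. Indeed, $D$ is monotone in $b$, and this kernel lies between a cutoff kernel and kernels of arbitrarily small order $\nu>0$.

## 4. The heat flow on $\mathcal S_N$

We first record what the entropy production controls on a single collision sphere.

**Lemma 4.1.** *Let $K$ be a Markov kernel that preserves a probability measure and has a bounded density with respect to it. Suppose that $K$ has norm less than one on the mean-zero functions in $L^2$. If $FK$ denotes the density obtained from a probability density $F$ after one step, then $\operatorname{Ent}F\le C_K\,H(F|FK)$.*

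*Proof.* Put $G=FK$. The bound on the density of $K$ gives $\|G-1\|_\infty\le C_K\|F-1\|_1$. Hence $\|FK^n-1\|_2\le\frac12\|F-1\|_1$ for some $n$ depending only on $K$. It follows that
$$\|F-1\|_1\le2\|F-FK^n\|_1\le2n\|F-G\|_1 .$$
Therefore
$$\operatorname{Ent}F-H(F|G)=\int F\log G\le\int(F-1)(G-1)\le4n^2C_K\|F-G\|_1^2 .$$
Pinsker's inequality concludes the proof. ∎

**Lemma 4.2.** *Under Assumption 2.1, $\mathsf H(h)\le C\mathsf D(h)$. If $0<a<1$ and $2a\le\nu$, then also $\mathsf G^a(\sqrt h)\le C\mathsf D(h)$.*

*Proof.* For $\nu=2$, use Theorem A(a), the embedding $H^1\subset H^a$, and the Poincaré inequality.

Let $\nu<2$ and $\int h=1$. Let $K$ be the symmetric Markov kernel with density proportional to $\min(b,1)$. Its eigenvalues are averages of normalised zonal harmonics, which in positive degree have modulus less than one almost everywhere. Since $K$ is compact, Lemma 4.1 applies.

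Now $\mathsf D(h)$ dominates a multiple of the relative entropy of $h(\omega)K(\omega,\omega')$ with respect to $h(\omega')K(\omega,\omega')$. Passing to the first marginal gives $\mathsf D(h)\ge cH(h|hK)\ge c\,\mathsf H(h)$.

For the second claim, bound the small angles in $\mathsf G^a$ using $4(\sqrt x-\sqrt y)^2\le(x-y)\log(x/y)$. The other angles contribute at most $C\operatorname{Var}\sqrt h\le C\mathsf H(h)$. ∎

The next lemma is the source of the threshold $\gamma+\nu=2$. Let $N\ge4$, $|A|\in\{2,3\}$, and $m=\dim E_A$. From now on, $F_t$ denotes the heat flow on $\mathcal S_N$. Define
$$J_A(F)=\int\mathsf J_A(F)\,d\sigma=\int\frac{|P_Av\wedge P_A\nabla F|^2}F\,d\sigma,$$
and let $j_y(\tau)=\mathsf J\big(e^{\tau\Delta_\omega}F(y,\cdot)\big)$ be the Fisher information along the heat flow within one fibre.

**Lemma 4.3.** *For $F\ge0$ of finite entropy, we have $J_A(F_t)\le J_A(F)$. Moreover, for $0\le a<1$,*
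$$\int_0^\infty t^{-a}J_A(F_t)\,dt\le\int u_A^{1-a}\int_0^\infty\tau^{-a}e^{2m\tau}j_y(\tau)\,d\tau\,d\sigma .$$

*Proof.* Write $u=u_A=dN-|y|^2$. In the coordinates $(y,\omega)$, the metric of $\mathcal S_N$ is $|dy|^2+(d\sqrt u)^2+u\,|d\omega|^2$. Thus $\Delta$ is the sum of $u^{-1}\Delta_\omega$ and an operator in $y$ alone.

The diffusion generated by $\Delta$ does not hit $\{u=0\}$, which has codimension $m\ge2$. It is therefore a skew product [22]. Its component $Y_t$ is a reversible diffusion. Its component $\omega_t$ is an independent diffusion with generator $\Delta_\omega$, evaluated at the time
$$\tau_t=\int_0^t\frac{ds}{u(Y_s)} .$$
Consequently $F_t(y,\cdot)=\mathbb E_y\big[e^{\tau_t\Delta_\omega}F(Y_t,\cdot)\big]$.

Start $Y$ at equilibrium. Convexity of $\mathsf J$, followed by time reversal on $[0,t]$, which preserves $\tau_t$, gives
$$J_A(F_t)\le\mathbb E\,j_{Y_t}(\tau_t)=\mathbb E\,j_{Y_0}(\tau_t).\tag{4.1}$$
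Since $j_y$ is nonincreasing, the first claim follows.

Next, $\Delta u=2m-2\frac{N-1}Nu\le2m$, so $e^{-2m\tau_t}u(Y_t)$ is a supermartingale. The inverse clock $\vartheta_\tau=\inf\{t:\tau_t>\tau\}$ is a stopping time bounded by $dN\tau$. By optional stopping,
$$\mathbb E_y\vartheta_\tau=\int_0^\tau\mathbb E_yu(Y_{\vartheta_s})\,ds\le u(y)\,\ell(\tau),\qquad\ell(\tau)=\int_0^\tau e^{2ms}ds .$$
Jensen's inequality and $\ell(s)\ge s$ now give
$$\mathbb E_y\int_0^\infty t^{-a}\mathbf 1_{\{\tau_t\le\tau\}}\,dt=\frac{\mathbb E_y\vartheta_\tau^{1-a}}{1-a}\le u(y)^{1-a}\int_0^\tau\ell^{-a}\ell'\,ds\le u(y)^{1-a}\int_0^\tau s^{-a}e^{2ms}ds .$$
The nonincreasing function $j_y$ is a positive mixture of the indicators $\mathbf 1_{[0,\tau]}$. Integrating the last bound over this mixture and using (4.1) proves the second claim. ∎

The factor $e^{2m\tau}$ is compensated by the symmetry of $F$. The gain from symmetry on collision spheres is also central in [16, 17].

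**Proposition 4.4.** *Let $F\ge0$ be symmetric with finite entropy. Then*
$$\int_0^\infty J_A(F_t)\,dt\le C\int u_A\,\mathsf H_A(F)\,d\sigma.\tag{4.2}$$
*For a pair $e$ and $0<a<1$, we also have*
$$\int_0^\infty t^{-a}J_e(F_t)\,dt\le C\int r_e^{2-2a}\,\mathsf G^a_e(\sqrt F)\,d\sigma.\tag{4.3}$$

*Proof.* Fix a fibre and write $h=g^2=F(y,\cdot)$ and $h_\tau=e^{\tau\Delta_\omega}h$. By homogeneity we may assume $\int h=1$. We estimate the inner integral in Lemma 4.3.

*Large times.* Permutations of $A$ preserve the fibre and have no common nonzero fixed vector in $E_A$. Hence $h$ has no spherical harmonic of degree one. The next eigenvalue of $-\Delta_\omega$ is $2m$, and $p_1$ is smooth and positive. Thus, for $\tau\ge1$,
$$\mathsf J(h_\tau)\le C\|\nabla h_\tau\|_2^2\le Ce^{-4m\tau}\|h-1\|_1^2 .$$
We have $\|h-1\|_1^2\le2\mathsf H(h)$ and $\|h-1\|_1^2\le4\iint(g'-g)^2$. This settles the range $\tau\ge1$ in both estimates.

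*Small times.* Since $\int_0^1\mathsf J(h_\tau)\,d\tau\le\mathsf H(h)$, we obtain (4.2).

For (4.3), fix $\omega$ and put $\bar g=\int p_\tau(\omega,\omega')g'\,d\omega'$. Then
$$\nabla h_\tau(\omega)=\int\nabla p_\tau\,(g'-\bar g)(g'+\bar g)\,d\omega',\qquad\int p_\tau(g'+\bar g)^2d\omega'\le4h_\tau(\omega).$$
By the Cauchy–Schwarz inequality,
$$\frac{|\nabla h_\tau|^2}{h_\tau}(\omega)\le4\int\frac{|\nabla p_\tau|^2}{p_\tau}(g'-\bar g)^2\,d\omega'.$$
By Theorem A(b,c), both $p_\tau$ and $\tau|\nabla p_\tau|^2/p_\tau$ are at most $C\tau^{-(d-1)/2}e^{-\theta^2/(C\tau)}$ for $\tau\le1$. Also $(g-\bar g)^2\le\int p_\tau(g'-g)^2d\omega'$. Therefore
$$\mathsf J(h_\tau)\le C\tau^{-1-(d-1)/2}\iint e^{-\theta^2/(C\tau)}(g'-g)^2\,d\omega\,d\omega'.$$
Multiplying by $\tau^{-a}$ and integrating over $(0,1)$ gives at most $C\mathsf G^a(g)$. ∎

## 5. Proof of Theorem 3.1

Let $f$ be normalised with finite entropy, and let $V$ have law $f^{\otimes N}$. Put
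$$\bar V=\frac1N\sum_iV_i,\qquad\Theta=\frac1{dN}\sum_i|V_i-\bar V|^2,\qquad W_i=\frac{V_i-\bar V}{\sqrt\Theta}.$$
Given $(\bar V,\Theta)$, the vector $W$ has a symmetric density $F^{\bar V,\Theta}$ on $\mathcal S_N$. Its entropy is almost surely finite, by the chain rule applied to $H(f^{\otimes N}|M^{\otimes N})$. Collisions preserve $(\bar V,\Theta)$, and $\mathsf D$ is homogeneous of degree one. Hence
$$(N-1)D(f)=\mathbb E\big[\Theta^{\gamma/2}D_N(F^{\bar V,\Theta})\big]\ge\lambda_N\,\mathbb E\big[\Theta^{\gamma/2}\operatorname{Ent}F^{\bar V,\Theta}\big].\tag{5.1}$$

Fix a bounded Lipschitz function $\varphi$ and a small $\varepsilon>0$. The event $\Omega_\varepsilon=\{|\bar V|+|\sqrt\Theta-1|\le\varepsilon\}$ has probability tending to one. On this event,
$$\Big|\sum_i\varphi(W_i)-\sum_i\varphi(V_i)\Big|\le C_\varphi\varepsilon N .$$
In the special case $f=M$, the vector $W$ has law $\sigma$ and is independent of $(\bar V,\Theta)$. This case shows that
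$$\log\int e^{\sum_i\varphi(v_i)}d\sigma\le N\log\int e^\varphi M+C_\varphi\varepsilon N+o(1).$$
For general $f$, the variational formula for the entropy then gives
$$\liminf_{N\to\infty}\frac1N\mathbb E\big[\mathbf 1_{\Omega_\varepsilon}\operatorname{Ent}F^{\bar V,\Theta}\big]\ge\int\varphi f-\log\int e^\varphi M-2C_\varphi\varepsilon .$$
Insert this in (5.1), let $\varepsilon\to0$, and take the supremum over $\varphi$. We obtain $D(f)\ge(\limsup_N\lambda_N)H(f|M)$. ∎

**Remark 5.1.** The proof uses only that $\mathsf D$ is nonnegative and homogeneous. It applies equally with $\mathsf H$ in place of $\mathsf D$.

## 6. Proof of Theorem 3.2

We first treat three particles. For spectral gaps, a reduction to this case is due to Caputo [3].

**Lemma 6.1.** *Let $N=3$. Every $F\ge0$ of finite entropy on the unit sphere of $E$ satisfies*
$$\operatorname{Ent}F\le C\sum_e\int u_e\,\mathsf H_e(F).$$

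*Proof.* Call a pair $e$ *active* if $u_e>1/5$. This property is constant on $e$-fibres. Since $\sum_eu_e=3/2$, the triangle inequality shows that at most one pair is inactive at any point.

Let $\Pi_e$ resample $\omega_e$ uniformly if $e$ is active, and do nothing otherwise. It is an orthogonal projection in $L^2$. We check that $K=(\Pi_{12}\Pi_{23}\Pi_{31})^8$ satisfies the hypotheses of Lemma 4.1.

*Step 1: $K$ has a bounded density.* Two consecutive attempts cannot both be refused. Hence at least twelve moves are accepted, and consecutive accepted moves involve different pairs.

If $k$ is the index outside $e$, the $e$-fibres are labelled by $y_e=\sqrt{3/2}\,v_k$, and $u_e=1-|y_e|^2$. An active pair has its label in $U=\{|y|^2<4/5\}$. After a move at label $y\in U$, the label of either other pair is
$$y'=-\tfrac12y+\rho\,\omega,\qquad\rho=\tfrac{\sqrt3}2\sqrt{1-|y|^2}\ge c,$$
with $\omega$ uniform. This law is at most $C\delta_0(\Phi(y,y'))\,dy'$, where $\delta_0$ is the Dirac mass and
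$$\Phi(y,y')=|y|^2+y\cdot y'+|y'|^2-\tfrac34 .$$
By the coarea formula, two such steps within $U$ have a density bounded by a multiple of the symmetric kernel
$$k_2(y,y'')=\int\delta_0(\Phi(y,y'))\,\delta_0(\Phi(y',y''))\,dy'.$$
Write $y''=y+tn$ with $|n|=1$. For $y'$ as above, $\Phi(y',y'')=t\rho\,(n\cdot\omega+s)$, where $s=(t+\frac32n\cdot y)/\rho$. The density of $n\cdot\omega$ at $-s$ is at most $C(1-s^2)^{-1/2}$. Therefore
$$k_2(y,y'')\le Ct^{-1}(1-s^2)^{-1/2}\mathbf 1_{\{|s|<1\}} .$$
In polar coordinates, $\int_Uk_2(y,\cdot)^{5/4}$ is bounded by integrals of $Ct^{-1/4}(1-s^2)^{-5/8}\mathbf 1_{\{|s|<1\}}$ over $0<t<2$. These are uniformly bounded because $\frac14+\frac58<1$. By Young's inequality, $k_2$ maps $L^p(U)$ to $L^q(U)$ with $1/q=1/p-1/5$. Thus ten steps produce a bounded density.

Now fix the pattern of accepted moves and discard the constraints imposed by the refusals. The last accepted label has a bounded density on $U$, and the final point is uniform on its fibre. The equilibrium density of a label is bounded below on $U$. Summing over the finitely many patterns completes the step.

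*Step 2: $K$ contracts mean-zero functions.* By Step 1, $K$ is a compact product of orthogonal projections. It suffices to show that a function $h$ fixed by every $\Pi_e$ is constant.

Near any point, some two pairs are active. There $h$ is annihilated, in the sense of distributions, by their infinitesimal rotations and by all brackets of these. Identify $E$ with $\mathbb R^d\otimes\mathbb R^2$, so that $E_e=\mathbb R^d\otimes n_e$. The unit vectors $n_e$ are pairwise neither parallel nor orthogonal.

For a coordinate plane $\pi\subset\mathbb R^d$, identify $\pi\otimes\mathbb R^2$ with $\mathbb C^2$. Rotation of $\omega_e$ in $\pi$ is then generated by $i\,n_en_e^{\mathsf T}$. Two of these matrices generate a Lie algebra containing $\mathfrak{su}(2)$, and $SU(2)$ acts transitively on the spheres of $\mathbb C^2$.

Hence, if $\xi$ is orthogonal at $v$ to all the vector fields obtained, the components of $v$ and $\xi$ in $\pi\otimes\mathbb R^2$ are linearly dependent for every $\pi$. Every $2\times2$ minor of $(v,\xi)$ then vanishes, so $\xi$ is parallel to $v$. The fields therefore span the tangent space, and $h$ is locally constant. As the sphere is connected, $h$ is constant.

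*Step 3: comparison of path laws.* Let $\int F=1$. Starting from $F$, run the same 24 attempts, but resample each active fibre from the conditional law of $F$. This chain has law $F$ at every step. By the chain rule, the relative entropy of its path with respect to that of the uniform chain started from $F$ equals
$$8\sum_e\int\mathbf 1_{\{u_e>1/5\}}\mathsf H_e(F)\le40\sum_e\int u_e\mathsf H_e(F).$$
This quantity bounds the relative entropy $H(F|FK)$ of the endpoints. Lemma 4.1 concludes the proof. ∎

*Proof of Theorem 3.2.* By Lemma 6.1 we may assume $N\ge4$. Let $X$ be an $N\times N$ matrix with zero row and column sums. It is orthogonal to every array that depends on a single index. Hence
$$N\|X\|^2\le\sum_{i,j,k}(X_{jk}-X_{ik}-X_{ji}+X_{ii})^2\le48\sum_{|A|=3}\|P_AXP_A\|^2 .$$
Here the norm is Hilbert–Schmidt and $P_A$ acts on $\mathbb R^N$. For the second inequality, note that a summand vanishes if $j=i$ or $k=i$. Otherwise it is at most $4\|P_AXP_A\|^2$ for any $A\supset\{i,j,k\}$, and each $A$ contains twelve such triples.

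Let $\xi$ be tangent to $\mathcal S_N$ at $v$. Apply this bound to $X_{jk}=v_j^\alpha\xi_k^\beta-\xi_j^\alpha v_k^\beta$ and sum over the components $\alpha,\beta$. We get
$$dN^2|\xi|^2\le48\sum_{|A|=3}|P_Av\wedge P_A\xi|^2 .$$
Taking $\xi=\nabla F_t$ and using (4.2), we obtain
$$\operatorname{Ent}F=\int_0^\infty I(F_t)\,dt\le\frac C{N^2}\sum_{|A|=3}\int u_A\mathsf H_A(F)\,d\sigma .$$
Lemma 6.1, rescaled to each $A$-fibre, gives
$$\int u_A\mathsf H_A(F)\,d\sigma\le C\sum_{e\subset A}\int u_e\mathsf H_e(F)\,d\sigma .$$
Each pair lies in $N-2$ triples, and the theorem follows. ∎

## 7. Proof of Theorem 3.3

For $\xi$ tangent to $\mathcal S_N$ at $v$, define
$$Q(\xi)=\frac1N\sum_e|P_ev\wedge P_e\xi|^2,\qquad\mathcal Q(F)=\frac1N\sum_eJ_e(F)=\int\frac{Q(\nabla F)}F\,d\sigma .$$
The form $Q$ degenerates when the velocities are collinear. We measure this by
$$T=\frac1{dN}\sum_iv_i\otimes v_i,\qquad\delta=1-\operatorname{tr}T^2 .$$
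The eigenvalues $T_1\ge\dots\ge T_d\ge0$ sum to one. Thus $T_1^2\le\operatorname{tr}T^2\le T_1$, and $1-T_1\le\delta\le2(1-T_1)$.

The first inequality below is a particle version of the Desvillettes–Villani inequality [13]; see also [23].

**Lemma 7.1.** *For every tangent vector $\xi$,*
$$Q(\xi)\ge c\,\delta|\xi|^2,\qquad|\nabla\delta\cdot\xi|^2\le\frac{C\delta}NQ(\xi),\qquad|\nabla\delta|^2\le\frac{C\delta}N .$$
*Moreover, $\Delta\delta\le4$ everywhere, and $\Delta\delta\ge1$ on $\{\delta\le1/8\}$ for large $N$.*

*Proof.* We have
$$8NQ(\xi)=\sum_{i,j}\big|(v_i\wedge\xi_i+v_j\wedge\xi_j)-(v_i\wedge\xi_j+v_j\wedge\xi_i)\big|^2 .$$
The second bracket sums to zero in each index, so the two arrays are orthogonal. Dropping the first gives
$$8NQ(\xi)\ge2\sum_{i,j}|v_i\wedge\xi_j|^2+2\Big|\sum_iv_i\otimes\xi_i\Big|^2-2(v\cdot\xi)^2 .$$
Since $v\cdot\xi=0$, we obtain
$$Q(\xi)\ge\frac d4\sum_j\xi_j\cdot(1-T)\xi_j,\tag{7.1}$$
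which proves the first inequality.

The spherical gradient of $\delta$ is $(\nabla\delta)_j=\frac4{dN}(\operatorname{tr}T^2-T)v_j$. It vanishes where $\delta=0$. Elsewhere,
$$\sum_j(\nabla\delta)_j\cdot(1-T)^{-1}(\nabla\delta)_j=\frac{16}{dN}\sum_{\alpha=1}^d\frac{T_\alpha(\operatorname{tr}T^2-T_\alpha)^2}{1-T_\alpha}\le\frac{48\,\delta}{dN}.$$
Indeed, the term $\alpha=1$ is at most $1-T_1$, and each other term is at most $2T_\alpha$. This proves the third inequality. The second follows from (7.1) and the Cauchy–Schwarz inequality.

Finally, identify $E$ with the space of $d\times(N-1)$ matrices. The quartic polynomial $\operatorname{tr}\big((vv^{\mathsf T})^2\big)$ has Euclidean Laplacian $4(d+N)|v|^2$. Subtracting the radial part gives
$$\Delta\delta=\frac4{dN}\Big[(d-1)(N-2)-\big(d(N-1)+2\big)\delta\Big],$$
from which the last two claims follow. ∎

**Lemma 7.2** (Hardy inequality). *For large $N$ and every smooth positive probability density $F$,*
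$$N\int_{\{\delta\le1/16\}}\frac F\delta\,d\sigma\le C\mathcal Q(F)+\frac CN .$$

*Proof.* Let $\chi$ be a fixed smooth function of $\delta$ with values in $[0,1]$, equal to one for $\delta\le1/16$ and to zero for $\delta\ge1/8$. For $0<\varepsilon<1$, put $Z=\chi^2\nabla\delta/(\delta+\varepsilon)$. By Lemma 7.1 and Young's inequality,
$$\operatorname{div}Z\ge\Big(1-\frac CN\Big)\frac{\chi^2}{\delta+\varepsilon}-\frac{C\chi}N\ge\frac{\chi^2}{2(\delta+\varepsilon)}-\frac C{N^2}.$$
Let $X=\int\chi^2F/(\delta+\varepsilon)\,d\sigma$. Integrating by parts and using Lemma 7.1 again, we find
$$\frac X2-\frac C{N^2}\le-\int Z\cdot\nabla F\,d\sigma\le C\sqrt{X\mathcal Q(F)/N}.$$
Thus $NX\le C\mathcal Q(F)+C/N$. Let $\varepsilon\to0$. ∎

**Proposition 7.3.** *Let $0<a<1$. For large $N$ and every $F\ge0$ of finite entropy,*
$$\operatorname{Ent}F\le C\int_0^1t^{-a}\mathcal Q(F_t)\,dt+\frac CN\int F\,d\sigma .$$

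*Proof.* Assume $\int F=1$, and write $F_t(B)=\int_BF_t\,d\sigma$. Let $s_0=1/192$ and $t_0=s_0^{1/a}$. For $t\le t_0$, set $s=t^a\ge t$.

By Lemma 7.1, the region $\{\delta\ge s\}$ contributes at most $Ct^{-a}\mathcal Q(F_t)$ to $I(F_t)$.

For the remaining region, take a cutoff $\zeta$, a fixed smooth function of $\delta/s$, equal to one for $\delta\le s$ and to zero for $\delta\ge2s$. Then $|\nabla\zeta|^2\le C/(Ns)$. Multiply the Li–Yau inequality by $\zeta^2$, integrate by parts, and absorb the cross term. This gives
$$\int\zeta^2\frac{|\nabla F_t|^2}{F_t}\,d\sigma\le\int\Big(\frac{dN}t\zeta^2+4|\nabla\zeta|^2\Big)F_t\,d\sigma\le\frac{CN}tF_t(\delta\le2s).$$

We now wait until time $s$. Since $\Delta\delta\le4$, a diffusion that satisfies $\delta\le2s$ at time $t$ has $\mathbb E\delta\le6s$ at time $s$. Markov's inequality and Lemma 7.2 then yield
$$NF_t(\delta\le2s)\le2NF_s(\delta\le12s)\le Cs\Big(\mathcal Q(F_s)+\frac1N\Big).$$
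Since $dt/t=ds/(as)$, we conclude that
$$\int_0^{t_0}I(F_t)\,dt\le C\int_0^{t_0}t^{-a}\mathcal Q(F_t)\,dt+C\int_0^{s_0}\Big(\mathcal Q(F_s)+\frac1N\Big)ds .$$
The claim follows from (2.1). ∎

*Proof of Theorem 3.3.* We have $r_e^2\le2dN$. Hence Theorem 3.2 and Lemma 4.2 give $\lambda_N\ge cN^{\gamma/2-1}$. This settles the case $\gamma=2$, as well as any bounded range of $N$.

*Step 1: a defective inequality.* Let $\gamma<2$ and $\gamma+\nu\ge2$, and let $N$ be large. If $\gamma>0$, choose $a=1-\gamma/2$, so that $2a\le\nu$, and set
$$\mathcal E(g)=\frac1N\sum_e\int r_e^\gamma\,\mathsf G^a_e(g)\,d\sigma .$$
If $\gamma=0$, then $\nu=2$. In that case choose $a=1/2$ and set
$$\mathcal E(g)=\frac1N\sum_e\int|\nabla_{\omega_e}g|^2\,d\sigma .$$
In both cases, $\mathcal E$ does not increase when $g$ is composed with a $1$-Lipschitz function. Also $\mathcal E(\sqrt F)\le CD_N(F)$, by Lemma 4.2 in the first case and by definition in the second.

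Combine Proposition 7.3 with (4.3) in the first case, and with $J_e(F_t)\le J_e(F)$ in the second. For every symmetric $g$ such that $g^2$ has finite entropy, we obtain
$$\operatorname{Ent}(g^2)\le C\mathcal E(g)+\frac CN\int g^2\,d\sigma.\tag{7.2}$$

*Step 2: removing the defect.* Let $g_\pm$ be the positive and negative parts of $g$ minus a median of $g$. They are symmetric, and each vanishes on a set of measure at least $1/2$. By Jensen's inequality, $\operatorname{Ent}(g_\pm^2)\ge\log2\int g_\pm^2$.

For large $N$, (7.2) therefore gives $\int g_\pm^2\le C\mathcal E(g)$, and so $\operatorname{Var}g\le C\mathcal E(g)$. Applying (7.2) to $g-\int g$ and using Theorem B, we arrive at the logarithmic Sobolev inequality
$$\operatorname{Ent}(g^2)\le C\mathcal E(g).$$
Taking $g=\sqrt F$ proves $\lambda_N\ge c$.

*Step 3: below the threshold.* If $\gamma+\nu<2$, then $r_e^\gamma\ge(2dN)^{-\kappa}r_e^{2-\nu}$. It remains to apply the uniform bound for the exponent $2-\nu$, with the same angular kernel. ∎

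## 8. Proof of Theorem 3.4

We use sums of two Maxwellians. Such states go back to Bobylev and Cercignani [2], and were adapted to Kac's model in [6, 14].

**Lemma 8.1.** *Let $f(v)=c_0e^{-\beta|v|^2}\big(1+e^{\alpha|v|^2-L}\big)$ with $c_0>0$, $0<\alpha\le1$, and $L\ge1$. Put $q(v)=\big(1+e^{L-\alpha|v|^2}\big)^{-1}$. On every collision sphere,*
$$\mathsf D(f\otimes f)\le CL^{1-\nu/2}\big(r|v+v_*|\big)^{\nu/2}\int(q+q_*)ff_*\,d\omega,$$
*where a star denotes evaluation at $v_*$.*

*Proof.* Let $\psi(s)=\log(1+e^{\alpha s-L})$. By conservation of energy,
$$\Xi:=\log\frac{ff_*}{f'f'_*}=\psi(|v|^2)+\psi(|v_*|^2)-\psi(|v'|^2)-\psi(|v_*'|^2).$$

Since $\psi$ is convex, $\Xi\le\alpha(q-q_*)(|v|^2-|v'|^2)$. The average of $|v|^2-|v'|^2$ over the $\omega'$ at a given angle $\theta$ is $\frac{1-\cos\theta}2(|v|^2-|v_*|^2)$.

On the other hand, $\psi(s)-\alpha s$ has oscillation at most $L+\log2$ on $[0,\infty)$, so $\Xi\le4L$. If $q,q_*\le1/2$, then $\Xi\le-\log(1-q)-\log(1-q_*)\le2(q+q_*)$. In all cases, therefore, $\Xi\le8L(q+q_*)$.

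The average $\bar\Xi(\theta)$ of $\Xi$ at angle $\theta$ thus satisfies
$$\bar\Xi(\theta)\le C(q+q_*)\min\big(\theta^2r|v+v_*|,\,L\big).$$
For $\nu<2$, we have $\mathsf D(f\otimes f)=\lim_{\eta\to0}\iint_{\theta>\eta}b\,ff_*\bar\Xi$. It suffices to note that $\int b\min(\theta^2x,L)\,d\omega'\le Cx^{\nu/2}L^{1-\nu/2}$ for all $x>0$. For $\nu=2$, use $\mathsf J(h)=-\int h\,\Delta_\omega\log h$ and $-\Delta_\omega\log(ff_*)=\lim_{\theta\to0}2(d-1)\theta^{-2}\bar\Xi(\theta)$. ∎

*Proof of Theorem 3.4(a).* For large $R$, put $\varepsilon=e^{-(\log R)^2}$ and
$$f_R=(1-\varepsilon)M_s+\varepsilon M_{R^2},\qquad(1-\varepsilon)s+\varepsilon R^2=1 .$$
Since $\varepsilon$ decays faster than any power of $R$, we have $f_R\to M$ in the Schwartz topology and $f_R\ge cM_{1/2}$.

Lemma 8.1 applies with $L\le C(\log R)^2$ and $qf_R=\varepsilon M_{R^2}$. Rescaling $v$ by $R$ and using $\gamma+\nu/2>-d$, we get
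$$D(f_R)\le CL\varepsilon\iint M_{R^2}(v)f_R(v_*)\,r^{\gamma+\nu/2}|v+v_*|^{\nu/2}\,dv\,dv_*\le CL\varepsilon R^{\gamma+\nu}.$$
On $\{|v|\ge R\}$ we have $\log(f_R/M)\ge1+R^2/4$. Since $f_R\log(f_R/M)-f_R+M\ge0$ everywhere, it follows that $H(f_R|M)\ge c\,\varepsilon R^2$. The ratio is therefore at most $CR^{\gamma+\nu-2}(\log R)^2$, which tends to zero. ∎

*Proof of Theorem 3.4(b).* Let $L=(2d+6)\log N$ and $\gamma'=\gamma+\nu/2\in(-d,2)$. Consider the probability density
$$F\propto\prod_{i=1}^N\big(e^{-|v_i|^2}+e^{-L}\big).$$
Expand the product. Then $F\sigma$ is the law of $v$ under a probability measure $\mathbb P$ on pairs $(S,v)$, with $S\subset\{1,\dots,N\}$, whose weight is
$$e^{-L|S|}\exp\Big(-\sum_{i\notin S}|v_i|^2\Big).$$
Moreover, $q(v_i)=\mathbb P(i\in S\mid v)$. Lemma 8.1 with $\alpha=\beta=1$ gives
$$D_N(F)\le CL^{1-\nu/2}N^{\nu/4}\,\mathbb E\Big[\frac1N\sum_{i\in S}\sum_{j\ne i}|v_i-v_j|^{\gamma'}\Big].\tag{8.1}$$

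*Step 1: Gaussian domination.* Realise $v$ as the radial projection of a point $x$ in the shell $\Sigma=\{x\in E:dN\le|x|^2\le dN+1\}$, equipped with Lebesgue measure. Replacing $v$ by $x$ changes the weights and the distances by bounded factors.

Let $|S|=k$ and $P=P_{S^c}$. The range of $P$ has codimension at most $dk$ in $E$. On $\Sigma$,
$$\exp\Big(-\sum_{i\notin S}|x_i|^2\Big)\le C\exp\Big(-|Px|^2-\frac{|x-Px|^2}N\Big).$$
The right side is at most $C\pi^{d(N-1)/2}N^{dk/2}$ times the density of a centred Gaussian law $\mathcal G_S$ on $E$, whose covariance lies between $\frac12$ and $\frac N2$.

For $S=\{i\}$, we have $\sum_{j\ne i}|x_j|^2=|Px|^2+|x_i|^2/(N-1)\le|Px|^2+C$ on $\Sigma$. The event $|Px|^2\le\frac34dN$ has Gaussian probability at least $1/3$. On it, the remaining $d$ coordinates range over a shell of volume at least $c$. So the total weight of $S=\{i\}$ is at least $ce^{-L}\pi^{d(N-1)/2}$.

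Consequently, for every $S$,
$$\mathbb P(S,dx)\le Ce^{-L(k-1)}N^{dk/2}\,\mathbf 1_\Sigma(x)\,\mathcal G_S(dx).\tag{8.2}$$

*Step 2: one particle carries the excess energy.* Call $(S,x)$ *good* if $S=\{i\}$ is a singleton, $|Px|^2\le\frac34dN$, and $|(Px)_j|^2\le N/100$ for all $j$. For large $N$, a good configuration satisfies $|v_i|^2\ge dN/6$ and $c\sqrt N\le|v_i-v_j|\le C\sqrt N$ for all $j\ne i$.

For $k\le1$, the points of $\Sigma$ that are not good have $\mathcal G_S$-measure at most $e^{-cN}$, by Gaussian concentration. For $k\ge2$, the prefactors in (8.2), summed over all $S$, add up to at most $CN^{-d-4}$. Thus the good event has probability tending to one.

Since $-d<\gamma'<2$, there is $p>1$ such that $|x_i-x_j|^{\gamma'}$ has norm at most $CN$ in every $L^p(\mathcal G_S)$. By Hölder's inequality, the complement of the good event contributes at most $CN^{-d}$ to the expectation in (8.1). The good event contributes at most $CN^{\gamma'/2}$. Hence
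$$D_N(F)\le C(\log N)^{1-\nu/2}N^{(\gamma+\nu)/2}.$$

Finally, the set $B=\{\max_i|v_i|^2\ge dN/6\}$ satisfies $F(B)\to1$ and $\sigma(B)\le e^{-cN}$. Therefore
$$\operatorname{Ent}F\ge F(B)\log\frac1{\sigma(B)}-\log2\ge cN .$$
Dividing the last two estimates proves the claim. ∎

## 9. Proof of Theorem 3.5

If $\gamma+\nu<2$, Theorem 3.4 gives $\lambda_\infty=0$ and $\lambda_N\to0$.

If $\gamma+\nu\ge2$ and $\gamma\le2$, Theorems 3.1 and 3.3 give $\lambda_\infty\ge\inf_N\lambda_N>0$.

It remains to treat $\gamma>2$. By Theorem 3.2 and Remark 5.1, there is $c_1>0$ such that
$$c_1H(f|M)\le\iint r^2\,\mathsf H(f\otimes f)\,dv\,dv_* .$$
The density $M\otimes M$ is constant on collision spheres. The chain rule for relative entropy therefore gives $\iint\mathsf H(f\otimes f)\,dv\,dv_*\le2H(f|M)$. Using $r^2\le\eta^2+\eta^{2-\gamma}r^\gamma$ and Lemma 4.2, we obtain, for every $\eta>0$,
$$c_1H(f|M)\le2\eta^2H(f|M)+C\eta^{2-\gamma}D(f).$$
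Choosing $\eta^2=c_1/4$ completes the proof. ∎
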